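# The Galois group of every sparse polynomial system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Galois group of the general system of $n$ Laurent polynomial equations in $n$ unknowns with arbitrary prescribed supports, including all lacunary and triangular systems. A permutation of the roots lies in the group if and only if it preserves the multiplicative relations among the coordinates of the roots and the face resultants. We also construct the group explicitly from the lattice geometry of the supports. Both descriptions hold when only a prescribed subset of the coefficients varies, and the second also gives the Galois group over $\mathbb Q$.

## 1. Introduction

Let $A=(A_1,\dots,A_n)$ be finite subsets of $\mathbb Z^n$ with positive mixed volume. Consider the system
$$f_i(x)=\sum_{a\in A_i}c_{i,a}x^a=0,\qquad i=1,\dots,n.$$
For general coefficients, its set $X$ of roots in $(\mathbb C^*)^n$ has $\mathrm{MV}(A)$ elements [Be]. Loops in the space of coefficients permute $X$. The resulting group $G$ is the Galois group of the system over $\mathbb C(c)$ [H].

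We also regard $A$ as the set of pairs $(i,a)$. For $B\subseteq A$, let $G_B$ be the group obtained by varying only the coefficients $c_B$, with the others fixed at general values. These restricted groups govern the sparse trace tests of Brysiewicz and Burr [BB].

### Previous results

The tuple $A$ is *lacunary* if its sets can be shifted into one proper sublattice. It is *triangular* if, for some $0<k<n$, some $k$ of its sets can be shifted into one sublattice of rank $k$. A tuple that is not triangular is *irreducible*.

- Esterov [E] posed the problem of computing $G$. He proved that $G$ is the symmetric group when $A$ is irreducible and not lacunary. He conjectured a wreath product for irreducible lacunary tuples and made no prediction for triangular ones.
- Esterov and Lang [EL1] proved this conjecture for a large class of tuples and disproved it in general. They left open how to decide it for every irreducible tuple, how to compute $G$ when it fails, and how to treat triangular tuples.
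- In [EL2] they treated triangular systems in two variables. They identified the product of the roots as a general obstruction and suggested its role in the irreducible lacunary case. They note that the general problem remains open even for $n=2$.
- Brysiewicz and Burr [BB] proved that $G_B$ is symmetric when $A$ is not lacunary and each $B\cap A_i$ is full-dimensional. For irreducible non-lacunary tuples, Barnhart, Brysiewicz, Burr and Yahl [BBBY] showed that a single varying coefficient suffices.

The survey [SY] records that there is "not even a conjecture about which groups can occur". Yahl has announced work on lacunary systems [Y]. I have not seen its details, and it may overlap with the case $B=A$ of Corollary 1 below.

### What is new

We determine $G_B$ for **every** $n$, $A$ and $B$. Theorem A characterizes its elements, and Theorem B constructs it combinatorially. Section 6 derives closed formulas and the Galois group over any subfield of $\mathbb C$.

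The proof adds one irreducible block of equations at a time and follows the logarithms of the roots. Applied to logarithms, the classical "transposition and double transitivity" argument [H, E] gives all the monodromy that the product of the roots does not detect. Projective duality then determines exactly which fibres over the preceding equations move independently. The use of winding numbers and of the product of the roots follows [EL1, EL2]. Block decompositions of sparse systems and of their discriminants appear in [BRSY, P].

## 2. The theorems

Write $\mathbf e(u)=\exp(2\pi\sqrt{-1}\,u)$, applied coordinatewise to vectors. We regard roots as holomorphic germs in $c$ at a very general base point. A *log root* is a germ $\xi$ with $\mathbf e(\xi)\in X$.

Let $\widetilde X$ be the set of log roots. A *$B$-loop* is a loop along which only $c_B$ varies. The $B$-loops induce a group $\Gamma_B$ of permutations of $\widetilde X$, and $G_B$ is the group induced on $X=\widetilde X/\mathbb Z^n$.

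### 2.1. Blocks

Translate the supports so that $0\in A_i$. For a family $F=(F_i)$ of finite sets, let $L(F)$ be the lattice generated by differences of points in the same $F_i$. Its rank is the *rank* of $F$.

Since $\mathrm{MV}(A)>0$, every subfamily $A_I$ has rank at least $|I|$. Choose a maximal chain
$$\emptyset=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_s=\{1,\dots,n\}$$
of sets for which equality holds. Let $M_j$ be the saturation of $L(A_{I_j})$ in $\mathbb Z^n$. After a change of basis, $M_j=\mathbb Z^{|I_j|}$.

The $j$-th *block* is $E=(A_i)_{i\in I_j\setminus I_{j-1}}$. We use the following notation for it, suppressing $j$.

- The block has $r$ equations, $M=M_j$, and $M'=M_{j-1}$. A bar denotes the image in $M/M'=\mathbb Z^r$.
- Its variables are $(z,y)$, where $z$ consists of the variables of the preceding blocks and $y\in(\mathbb C^*)^r$.
- $L=L(E)$ and $\Lambda=\operatorname{Hom}(\bar L,\mathbb Z)\subset\mathbb Q^r$. We view elements of $\Lambda$ as linear forms on $M_{\mathbb Q}$ that vanish on $M'$.
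- $d$ is the mixed volume of $\bar E$ with respect to the lattice $\bar L$. For fixed $z$, the block is a system on the torus $\mathbb T=\operatorname{Hom}(\bar L,\mathbb C^*)=\mathbb C^r/\Lambda$, where it generically has $d$ roots.
- For a family $F$ of subsets of sets of the block, $P_F=L(F)\cap M'$.

By maximality of the chain, $\bar E$ is irreducible:
$$\text{every nonempty proper subfamily }\bar A_J\text{ of }\bar E\text{ has rank}>|J|.\tag{1}$$

We fix a weight function $\omega:A\to\mathbb R$ whose values are linearly independent over $\mathbb Q$.

### 2.2. Face resultants

For primitive $\gamma\in\Lambda$, let $A_i^\gamma$ be the subset of $A_i$ on which $\gamma$ is minimal. Consider the sets $J$ of indices in the block for which $(\bar A_i^\gamma)_{i\in J}$ has rank less than $|J|$. If there is exactly one minimal such $J$, we call $F(\gamma)=(A_i^\gamma)_{i\in J}$ an *essential face*. This happens only when $\gamma$ is a facet normal of the Minkowski sum of $\bar E$.

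For such $\gamma$, let $S$ be the saturation of $L(\overline{F(\gamma)})$ in $\bar L$, and put
$$\mu_\gamma=[S:L(\overline{F(\gamma)})]\cdot \mathrm{MV}_{(\bar L\cap\gamma^\perp)/S}\big(\bar A_i^\gamma: i\notin J\big).$$
Here the sets are translated into $\gamma^\perp$ and projected, and an empty mixed volume is $1$. Different vectors $\gamma$ may give the same essential face $F$. Define
$$v_F=\sum_{\gamma:\,F(\gamma)=F}\mu_\gamma\,\gamma\ \in\Lambda .$$

Let $\mathrm{Elim}_{\bar F}$ be the irreducible polynomial that vanishes on the solvable systems with supports $\bar F$ [St]. Evaluate it on the polynomials $f_i^F=\sum_{a\in F_i}c_{i,a}x^a$, regarded as polynomials in $y$. The result is the *face resultant* $R_F(z)$, a polynomial in the coefficients of the block and in $z^{\pm1}$.

In $R_F(z)$, each monomial in $c$ is accompanied by a single monomial in $z$. We multiply $R_F$ by a monomial in $z$ so that its term of least $\omega$-weight does not involve $z$. For $x\in X$, we write $R_F(x)$ for its value at the relevant coordinates of $x$.

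A *multiplicative relation* is an identity
$$\prod_{x\in X}\Big(x^{m_x}\prod_F R_F(x)^{k_{x,F}}\Big)=\kappa,\qquad m_x\in\mathbb Z^n,\quad k_{x,F}\in\mathbb Z,\tag{2}$$
where $F$ runs over the essential faces of all blocks and $\kappa$ is independent of $c_B$. When $B=A$, this means that $\kappa$ is a complex number.

> **Theorem A.** For every $A$ and $B$, a permutation $\sigma$ of $X$ belongs to $G_B$ if and only if every relation (2) remains true when each root $x$ is replaced by $\sigma(x)$, with the exponents and $\kappa$ unchanged.

### 2.3. The combinatorial model

Suppose $\Lambda$ acts freely on a set $Y$ with $d$ orbits. The group $\operatorname{Aut}_\Lambda(Y)$ of equivariant permutations is $\Lambda\wr\mathfrak S_d$. Choose orbit representatives $\eta_1,\dots,\eta_d$ and write $g\eta_i=\eta_{\pi(i)}+\lambda_i$. The *displacement*
$$\delta(g)=\lambda_1+\dots+\lambda_d$$
does not depend on the representatives and defines a homomorphism to $\Lambda$.

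**Labels.** A *mixed cell* $C$ of a block is a choice of pairs $\{a_i,b_i\}\subseteq A_i$, one for each set in the block, with the following property. For some $u\in\mathbb R^r$ and all $i$, the function $\omega(i,a)+\langle u,\bar a\rangle$ is minimal on $A_i$ exactly at $a_i$ and $b_i$.

Fix an order on each pair, and let $L_C$ be generated by the vectors $a_i-b_i$. By [HS],
$$M_{\mathbb Q}=M'_{\mathbb Q}\oplus L_{C,\mathbb Q},\qquad \sum_C[\bar L:\bar L_C]=d.\tag{3}$$
Put
$$Y_j=\{(C,k): C\text{ a mixed cell},\ k\in(\tfrac12+\mathbb Z)^r\}.$$
An element $\tau\in\operatorname{Hom}(L,\mathbb Z)$ acts on $Y_j$ by $k_i\mapsto k_i+\tau(a_i-b_i)$. The subgroup $\Lambda$ acts freely with $d$ orbits.

Let $\Omega_j=Y_1\times\dots\times Y_j$ and $\Omega=\Omega_s$. The *phase* of $p\in\Omega_j$ is the unique $\theta_p\in\operatorname{Hom}(M_j,\mathbb Q)$ with $\langle\theta_p,a_i-b_i\rangle=k_i$ for all $i\in I_j$. The group $\mathbb Z^n$ acts on $\Omega$ by translating the phase and keeping the cells.

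**Coincidences.** For $p,q\in\Omega_j$, we define a subspace $K(p,q)\subseteq M_{j,\mathbb Q}$ recursively. For a subgroup $S\subseteq M_j$, write
$$p\equiv_S q\quad\text{if } S\subseteq K(p,q)\text{ and }\theta_q-\theta_p\text{ is integral on }S.$$
We will show that this means that the corresponding roots agree on all monomials in $S$.

For $j=0$, put $K=0$. For $j>0$, let $p',q'\in\Omega_{j-1}$ be the truncations of $p,q$, and put $K'=K(p',q')$.

- If $d\ge2$, put $K(p,q)=K'+L_{\mathbb Q}$ when the following three conditions hold: $p'\equiv_{P_E}q'$, the last cells of $p$ and $q$ agree, and $\theta_q-\theta_p$ is integral on $L$. Otherwise put $K(p,q)=K'$.
- If $d=1$, there is a single cell $C$. Put
$$K(p,q)=K'\oplus\{m\in L_{C,\mathbb Q}:\ \langle v_F,m\rangle=0\text{ whenever }p'\not\equiv_{P_F}q'\}.$$

**Frozen faces.** We also define subspaces $N_j\subseteq M_{j,\mathbb Q}$, starting from $N_0=0$. Let $F$ be an essential face of block $j$, or the block $E$ itself. Call $F$ *frozen* if $F\cap B=\emptyset$ and $P_F\subseteq N_{j-1}$.

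- If $d\ge2$, put $N_j=N_{j-1}+L_{\mathbb Q}$ when $E$ is frozen, and $N_j=N_{j-1}$ otherwise.
- If $d=1$, put $N_j=N_{j-1}\oplus\{m\in L_{C,\mathbb Q}:\langle v_F,m\rangle=0\text{ for all unfrozen essential faces }F\}$.

When $B=A$, nothing is frozen and this step can be ignored.

**The groups.** If $E$ is frozen, let $\Delta_j$ be trivial. Otherwise, let $\Delta_j$ consist of all families $(g_p)_{p\in\Omega_{j-1}}$ in $\operatorname{Aut}_\Lambda(Y_j)$ that satisfy two conditions.

- **(a)** If $p\equiv_{P_E}q$, and $\tau\in\operatorname{Hom}(L,\mathbb Z)$ agrees with $\theta_q-\theta_p$ on $P_E$, then $g_q=\tau g_p\tau^{-1}$.
- **(b)** There are functions $w_F:\Omega_{j-1}\to\mathbb Z$, constant on the classes of $\equiv_{P_F}$, such that $\delta(g_p)=\sum_F w_F(p)\,v_F$. The sum is over the unfrozen essential faces of the block.

Such a family acts on $\Omega$ by applying $g_p$ to the $j$-th coordinate, where $p$ consists of the first $j-1$ coordinates. All other coordinates are unchanged.

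> **Theorem B.** For every $A$ there is a $\mathbb Z^n$-equivariant bijection $\Omega\to\widetilde X$ under which, for every $B$,
> $$\Gamma_B=\Delta_s\rtimes\big(\Delta_{s-1}\rtimes(\cdots\rtimes\Delta_1)\big).$$
> Thus $G_B$ is the permutation group generated by $\Delta_1,\dots,\Delta_s$ on the finite set $\Omega/\mathbb Z^n$.

The relations $\equiv_S$ have finitely many classes. The theorem therefore gives generators of $G_B$ by a finite lattice computation, without solving any polynomial equation.

## 3. A single block

Fix a block $E$. In this section $z$ is an arbitrary point of $\operatorname{Hom}(M',\mathbb C^*)$. Substituting $z$ gives a surjective linear map $\mathrm{ev}_z:\mathbb C^E\to\mathbb C^{\bar E}$ onto the space of systems on $\mathbb T$ with supports $\bar E$.

The tuple $\bar E$ is irreducible and generates the character lattice of $\mathbb T$. We use three known results about it.

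**(K1)** [Be, St]. Outside the hypersurfaces $\mathrm{Elim}_{\bar F}=0$ and a set of codimension at least two, a system in $\mathbb C^{\bar E}$ has exactly $d$ roots in $\mathbb T$, counted with multiplicity.

**(K2)** [DS, Corollary 1.3, with the exponents computed in §3], refining a formula of Khovanskii. The roots $y_1,\dots,y_d\in\mathbb T$ of a general system satisfy
$$(y_1\cdots y_d)^m=\pm\prod_F\mathrm{Elim}_{\bar F}^{\langle v_F,m\rangle}\qquad(m\in\bar L).$$

**(K3)** [E, §3]. Let $\nabla$ be the closure of the set of systems having a root at which $\sum\lambda_i\,df_i=0$ with all $\lambda_i\ne0$. If $d\ge2$, then $\nabla$ is an irreducible hypersurface, and the other systems with a singular root lie in codimension at least two. A general member of $\nabla$ has exactly one singular root in $\mathbb T$, and this root has multiplicity two.

Define irreducible hypersurfaces in $\mathbb C^E$ by
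$$Z_F(z)=\{R_F(z)=0\}\quad(F\text{ an essential face}),\qquad Z_E(z)=\mathrm{ev}_z^{-1}(\nabla)\quad(d\ge2).$$

**Lemma 1.** Among these hypersurfaces, $Z_F(z)=Z_{F^*}(z^*)$ if and only if $F=F^*$ and $z|_{P_F}=z^*|_{P_F}$. For an essential face, this implies $R_F(z)=R_F(z^*)$. Moreover, the equation of $Z_F(z)$ involves every coefficient indexed by $F$.

*Proof.* Write $F=(F_i)_{i\in J}$. Consider the cone $\mathcal C_F(z)$ of linear forms
$$f\mapsto\sum_{i\in J}\lambda_i f_i^F(z,y),\qquad \lambda_i\in\mathbb C^*,\quad y\in(\mathbb C^*)^r.$$
Such a form has coordinates $\lambda_i(z,y)^a$ for $a\in F_i$, and zero elsewhere. The projective dual of this cone is the closure of the set of $f$ for which the $f_i^F(z,\cdot)$ have a common root where $\sum\lambda_i\,d_yf_i^F=0$ with all $\lambda_i\neq0$.

We claim that this dual is $Z_F(z)$. This is the Cayley trick [GKZ]. For $F=E$ it is the definition of $\nabla$.

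For an essential face, fix $y$ and consider the systems with $f^F(z,y)=0$. Their logarithmic differentials at $y$ range independently over the spaces $L(\bar F_i)_{\mathbb C}$. They are always dependent, because $\bar F$ has rank less than $|J|$. By minimality of $J$ and Rado's theorem on independent transversals, every proper subfamily of them is generically independent. Hence the dependence generically has all coefficients nonzero. This proves the claim.

By biduality [GKZ, Chapter 1], $Z_F(z)$ determines the closure of $\mathcal C_F(z)$. The nonzero coordinates of this cone recover $F$. Its general elements are conormals to $Z_F(z)$, which gives the last assertion.

For fixed $F$, the cones $\mathcal C_F(z)$ are cosets of one subtorus of $(\mathbb C^*)^F$. Two of them coincide exactly when some $(z,y)$ and $(z^*,y^*)$ agree on $L(F)$. Characters with values in $\mathbb C^*$ extend from subgroups, so such $y,y^*$ exist exactly when $z$ and $z^*$ agree on $L(F)\cap M'=P_F$.

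Finally, proportional polynomials $R_F(z)$ and $R_F(z^*)$ are equal, by our normalization. ∎

If $\mathbf e(\zeta)=z$, the *fibre over $\zeta$* is the set of $\xi=(\zeta,\eta)$ for which $\mathbf e(\xi)$ solves the block. For general coefficients, $\Lambda$ acts freely on it with $d$ orbits.

**Lemma 2.** Suppose $\zeta^*-\zeta$ is integral on $P_E$. Its restriction to $P_E$ extends to some $\tau\in\operatorname{Hom}(L,\mathbb Z)$. For each such $\tau$, there is a unique $t\in\operatorname{Hom}(M,\mathbb C)$ with $t|_L=\tau$ and $t|_{M'}=\zeta^*-\zeta$. Translation by $t$ maps the fibre over $\zeta$ onto the fibre over $\zeta^*$.

*Proof.* The extension exists because $L/P_E=\bar L$ is free. The two prescriptions for $t$ agree on $L\cap M'$, and $L+M'$ has finite index in $M$. Translation by $t$ changes no monomial of the block. ∎

For points $\eta,\eta^*$ in different orbits of a free $\Lambda$-set, the associated *reflection* exchanges $\eta+\lambda$ and $\eta^*+\lambda$ for every $\lambda\in\Lambda$. It fixes all other orbits pointwise.

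Reflections generate $\ker\delta$. Indeed, they give all permutations of a set of representatives. Products of two reflections on the same pair of orbits give the translations by $\lambda$ on one orbit and $-\lambda$ on the other.

A *meridian* of a hypersurface is a loop that approaches a general point of it, circles it once in a small transversal disc, and returns along the same path.

**Lemma 3.** If $d\ge2$, a meridian of $\nabla$ acts as a reflection on the preimage in $\mathbb C^r$ of the roots in $\mathbb T$. Every reflection is induced by a conjugate of this meridian.

*Proof.* By Lemma 1, $\nabla$ is not one of the hypersurfaces in (K1). A general member of $\nabla$ therefore has one double root and $d-2$ simple roots.

The incidence variety $\{(f,y):f(y)=0\}$ is a vector bundle over $\mathbb T$, so it is smooth. Near the double root it is a connected double cover branched along $\nabla$. A meridian thus exchanges two nearby roots, while all roots stay in small simply connected sets. On logarithms, this is a reflection.

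It remains to show that monodromy is transitive on ordered pairs $(\eta,\eta^*)$ lying over distinct roots $y,y^*\in\mathbb T$. Let $J$ be the set of $i$ for which $y/y^*$ is trivial on $L(\bar A_i)$. Since $y\ne y^*$, this is a proper subset of the indices of the block.

The pairs with a given $J$ form a set of dimension at most $2r-\operatorname{rk}L(\bar A_J)$. Vanishing at such a pair imposes $2r-|J|$ independent linear conditions on $f$. By (1), only $J=\emptyset$ occurs for $f$ in a dense Zariski open set.

The pairs $(\eta,\eta^*)\in\mathbb C^{2r}$ with $J=\emptyset$ form the complement of a proper analytic subset, which is connected. Over it, the triples $(f,\eta,\eta^*)$ with $f$ vanishing at both points form a vector bundle. Restricting $f$ to a dense Zariski open set removes a proper analytic subset of this connected manifold. The covering space of ordered pairs is therefore connected. ∎

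## 4. Proof of Theorem A

### 4.1. Setup

Let $U\subset\mathbb C^A$ be the Zariski open set on which the system and the subsystems $A_{I_j}$ have their generic numbers of simple roots and no $R_F(x)$ vanishes. By generic topological triviality [V], the projection $U\to\mathbb C^{A\setminus B}$ is a locally trivial fibration over a dense Zariski open set $U_0$. The homotopy exact sequence gives:

$(*)$ A loop in $U$ whose projection is a contractible loop in $U_0$ is homotopic to a $B$-loop.

"Very general" means that the coordinates of the base point are algebraically independent over a countable field of definition for these finitely many sets, for all $B$ and all subsystems. An algebraic condition over that field on coefficients and roots then holds at the base point only if it holds identically nearby.

Let $Q$ be the multiplicative group of germs generated by the coordinates of all roots and by all the $R_F(x)$. Put
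$$V=\{h:\mathbf e(h)\in Q\},\qquad V_0=\{h\in V: h\text{ is independent of }c_B\}.$$
Thus $\mathbb Z\subseteq V_0$ and $V/\mathbb Z=Q$.

Call an automorphism $\phi$ of $V$ *admissible* if it fixes $V_0$ pointwise and there is a permutation $\sigma$ of $X$ such that $\phi$ induces
$$x^m\mapsto\sigma(x)^m,\qquad R_F(x)\mapsto R_F(\sigma(x))$$
on $Q$. An admissible automorphism permutes the log roots. Continuation along any $B$-loop is admissible.

From now on $E$ is the last block, and primes refer to the subsystem formed by the preceding blocks.

Call an essential face $F$, or $F=E$, *inactive* if $F\cap B=\emptyset$ and $z|_{P_F}$ is independent of $c_B$ for $z\in X'$. Otherwise call it *active*. The choice of $z$ does not matter: the incidence variety of the subsystem is irreducible, so its roots are analytic continuations of one another. If a face is active, so is $E$. Section 5 shows that inactive is the same as frozen.

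### 4.2. The monodromy over a fixed subsystem

Suppose $\phi$ is admissible and fixes every log root of the subsystem. Let $g$ be its action on $\widetilde X$. For an essential face $F$ of $E$ and for $z\in X'$, define the winding number
$$w_F(z)=\phi(\ell)-\ell\in\mathbb Z,\qquad\text{where }\mathbf e(\ell)=R_F(z).$$

**Proposition 4.** The pair $(g,w)$ has the following properties.

1. $g$ preserves every fibre over $\widetilde X'$. If $\xi^*-\xi$ is integral on $L$, then $g\xi^*-g\xi=\xi^*-\xi$.
2. $w_F(z)$ depends only on $F$ and $z|_{P_F}$.
3. On the fibre over a logarithm of $z$, we have $\delta(g)=\sum_Fw_F(z)v_F$.
4. $w_F=0$ if $F$ is inactive, and $g$ is the identity if $E$ is inactive.

Conversely, every pair with these properties is produced by a $B$-loop that fixes $V'$ pointwise.

*Proof of necessity.* For property 1, $\phi$ fixes $\langle\xi^*-\xi,m\rangle$ for $m\in L$ and for $m\in M'$. These lattices span $M_{\mathbb Q}$, so $\phi$ fixes $\xi^*-\xi$. In particular, $g$ commutes with $\Lambda$.

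Property 2 follows from Lemma 1.

For property 3, take logarithms in (K2) and apply $\phi$. The sign and the normalizing monomial in $z$ contribute terms that $\phi$ fixes. What remains is $\langle\delta(g),m\rangle=\sum_Fw_F(z)\langle v_F,m\rangle$ for all $m\in\bar L$.

If $F$ is inactive, then $R_F(z)$ is independent of $c_B$ by Lemma 1, so $w_F=0$. If $E$ is inactive, Lemma 2 shows that a small change of $c_B$ moves each fibre by a translation vanishing on $L$. Thus $\langle\xi,m\rangle\in V_0$ for $m\in L$, and $\phi$ fixes $\xi$. This proves property 4.

*Proof of the converse.* Fix the coefficients $c'$ of the subsystem at their base values. We use loops in $\mathbb C^E$ that stay in $U$ and over $U_0$. They fix $V'$ pointwise. By the first part, applied with $B=A$, their pairs satisfy properties 1–3.

*Step 1: if $F$ is active, every meridian of $Z_F(z)$ is homotopic to a $B$-loop.*

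Let $\Sigma\subset\mathbb C^A$ be the preimage of the complement of $U_0$. By $(*)$, it suffices to show that $\{c'\}\times Z_F(z)\not\subseteq\Sigma$, since the small disc of the meridian then projects into $U_0$.

Suppose the inclusion holds. By genericity it holds for all nearby $c'$. Then $Z_F(z(c'))$ is an irreducible component of the proper slice $\Sigma_{c'}\subset\mathbb C^E$.

This slice is invariant under changes of the coefficients in $B\cap E$, and it does not depend on the other coefficients in $B$. The same is true of each of its finitely many components. By Lemma 1, $F\cap B=\emptyset$ and $z|_{P_F}$ is independent of $c_B$. This contradicts the assumption that $F$ is active.

*Step 2: reduction to $w=0$.*

Let $F$ be an essential face. By Lemma 1, a meridian of $Z_F(z)$ has $w_F(z^*)=1$ when $z^*|_{P_F}=z|_{P_F}$, and all its other winding numbers vanish. By Step 1, products of these meridians and their inverses realize, by $B$-loops, every $w$ allowed by properties 2 and 4.

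The pairs satisfying properties 1–4 form a group. We may therefore assume $w=0$.

*Step 3: the case $w=0$.*

Now $g$ lies in $\ker\delta$ on every fibre. If $d=1$ or $E$ is inactive, then $g$ is the identity. Assume that $d\ge2$ and $E$ is active.

Group the fibres into finitely many classes according to $z|_{P_E}$. By property 1 and Lemma 2, $g$ is determined by its restriction to one fibre in each class.

By Lemma 1, a general point of $Z_E(z)$ lies on no face hypersurface $Z_F(z^*)$ with $z^*\in X'$. It also lies on no $Z_E(z^*)$ from another class. By (K1) and (K3), a meridian of $Z_E(z)$ therefore has $w=0$ and acts trivially on the fibres of all other classes.

On a chosen fibre in the class of $z$, the meridian acts as a reflection. The map $\mathrm{ev}_z$ is a linear surjection, and deleting a proper subvariety induces a surjection on fundamental groups. Hence our loops realize the full monodromy of $\mathbb C^{\bar E}$ on this fibre. By Lemma 3, meridians of $Z_E(z)$ realize every reflection of it.

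Reflections generate $\ker\delta$, so we can realize $g$ one class at a time. By Step 1, the resulting loop is homotopic to a $B$-loop. ∎

### 4.3. Conclusion

We show by induction on $s$ that every admissible automorphism $\phi$ comes from a $B$-loop. The case $s=0$ is trivial.

The automorphism $\phi$ restricts to an admissible automorphism of $V'$. By induction, this restriction comes from a $B$-loop for the subsystem. That loop lifts, up to homotopy, to a $B$-loop for the whole system, because the $B$-slice of $U$ is a dense Zariski open subset of
$$(\text{the $B$-slice of }U')\times\mathbb C^{B\cap E}.$$
After composing with the inverse of this lift, we may assume that $\phi$ fixes $V'$. It is then determined by its pair $(g,w)$, and Proposition 4 realizes it by a $B$-loop.

Now suppose that $\sigma$ preserves all relations (2). It defines an automorphism of $Q$ that fixes $\mathbf e(V_0)$ pointwise. The group $V/V_0$ is finitely generated and torsion-free, so
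$$V=V_0\oplus\mathbb Zh_1\oplus\dots\oplus\mathbb Zh_k.$$
Define $\phi$ to be the identity on $V_0$, and let $\phi(h_i)$ be any logarithm of the image of $\mathbf e(h_i)$. This map fixes $\mathbb Z$ and induces the given automorphism of $V/\mathbb Z$. It is therefore an admissible automorphism, and so $\sigma\in G_B$.

Conversely, continuation along a $B$-loop preserves every relation (2). Theorem A is proved. ∎

## 5. Proof of Theorem B

Continuation along a path transports the statement between very general base points, so we may choose the base point. By induction on $s$, we construct one with positive real coordinates and a bijection $p\mapsto\xi_p$. Along with the theorem we prove two statements, for $m\in M_{s,\mathbb Q}$.

- **(α)** The germ $\langle\xi_q-\xi_p,m\rangle$ is constant if and only if $m\in K(p,q)$. In that case it equals $\langle\theta_q-\theta_p,m\rangle$.
- **(β)** The germ $\langle\xi_p,m\rangle$ is independent of $c_B$ if and only if $m\in N_s$.

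The case $s=0$ is trivial. Assume all of this for the subsystem. By (α), $p'\equiv_Sq'$ means that the corresponding roots of the subsystem agree on $S$. By (β), frozen and inactive mean the same for the last block.

### 5.1. Labelling the roots

We use the polyhedral degeneration of [HS]. For each $B$, choose finitely many loops generating $\Gamma'_B$. Along these loops, the roots $z$ of the subsystem stay in a compact subset of the torus.

In the last block, put $c_{i,a}=\beta_{i,a}\varepsilon^{\omega(i,a)}$ with $\beta_{i,a}\in[1,2]$ and $\varepsilon>0$. For a mixed cell $C$ with vector $u$, rescale $y$ by $\varepsilon^u$ and divide each equation by its lowest power of $\varepsilon$. As $\varepsilon\to0$, the block converges to the binomial system supported on $C$. The convergence is uniform in $\beta$ and in $z$ on our compact set.

The binomial roots are simple, so they persist. By (3), they account for all roots. Write $\lg$ for the principal logarithm divided by $2\pi\sqrt{-1}$. Each point $\xi$ of a fibre then belongs to one cell $C$ and satisfies
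$$\langle\xi,a_i-b_i\rangle=k_i+\lg(c_{i,b_i}/c_{i,a_i})+o(1),\qquad k_i\in\tfrac12+\mathbb Z.\tag{4}$$
The cell $C$ records the two largest terms in each equation.

For small $\varepsilon$, the map $\xi\mapsto(C,k)$ is a bijection from each fibre to $Y_s$. Labels stay constant when the fibre moves over the compact set. Fix a sufficiently small $\varepsilon$, and choose $\beta$ so that the base point is very general. This gives a bijection $\Omega=\Omega_{s-1}\times Y_s\to\widetilde X$. It is $\mathbb Z^n$-equivariant by (4).

### 5.2. The group

Run one of the chosen loops while holding the coefficients of the last block fixed. The last label does not change, so the loop acts as $g'\times\mathrm{id}$, where $g'$ is its action on $\Omega_{s-1}$. Thus $g'\mapsto g'\times\mathrm{id}$ splits the map $\Gamma_B\to\Gamma'_B$.

Proposition 4 describes the kernel. By (4), the translation $t$ of Lemma 2 acts on last labels as $\tau$. Property 1 therefore becomes condition (a). Properties 2–4 become condition (b), together with the convention for frozen blocks. The kernel is thus $\Delta_s$, as required.

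It remains to prove (α) and (β). Write $K'=K(p',q')$.

### 5.3. The case $d\ge2$

We first check that $\xi_q-\xi_p$ is integral on $L$ exactly when the three conditions in the definition of $K(p,q)$ hold.

Suppose it is integral on $L$. Then $p'\equiv_{P_E}q'$ and the last cells agree. Moreover, $\xi_q-\xi_p$ equals $\theta_q-\theta_p$ on $P_E$ by induction, and on $L_C$ by (4). These lattices span $L_{\mathbb Q}$, so the two differences agree on $L$.

Conversely, suppose the three conditions hold. Apply Lemma 2 with $\tau=(\theta_q-\theta_p)|_L$. The translate $\xi_p+t$ has label $q$, so it is $\xi_q$.

In this situation (α) follows by induction, because $M_{\mathbb Q}=L_{\mathbb Q}+M'_{\mathbb Q}$.

Now suppose that $\xi_q-\xi_p$ is not integral on $L$, and let $\lambda\in\Lambda$. In the fibre of $\xi_p$, translate the orbit of $\xi_p$ by $\lambda$ and another orbit by $-\lambda$. Extend this to the class of the fibre by Lemma 2, and by the identity to the other classes. By Proposition 4, this permutation belongs to $\Gamma_A$. It moves $\xi_p$ by $\lambda$, and it moves $\xi_q$ by $0$ or $-\lambda$.

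If $\langle\xi_q-\xi_p,m\rangle$ is constant, it follows that $\langle\lambda,m\rangle=0$ for all $\lambda$. Hence $m\in M'_{\mathbb Q}$, and (α) again follows by induction.

For (β), suppose first that $E$ is inactive. The proof of Proposition 4 shows that $\xi_p|_L$ is independent of $c_B$, so the required subspace is $N_{s-1}+L_{\mathbb Q}$. If $E$ is active, the translations just constructed belong to $\Gamma_B$. Independence of $c_B$ then forces $m\in M'_{\mathbb Q}$, so the subspace is $N_{s-1}$.

### 5.4. The case $d=1$

For $m\in L_C$, (K2) gives $x^m=\pm z^{m'}\prod_FR_F(z)^{\langle v_F,m\rangle}$ for some $m'\in M'$. As $\varepsilon\to0$, the leading terms of $x^m$ and of each $R_F(z)$ do not involve $z$. Hence $m'=0$, and
$$x^m=\pm\prod_FR_F(z)^{\langle v_F,m\rangle}\qquad(m\in L_C).\tag{5}$$

Let $z_p,z_q$ be the roots of the subsystem under $\xi_p,\xi_q$. For small $\varepsilon$, formulas (4) and (5) give
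$$\langle\xi_q-\xi_p,m\rangle=\langle\theta_q-\theta_p,m\rangle+\sum_F\langle v_F,m\rangle\lg\frac{R_F(z_q)}{R_F(z_p)}\qquad(m\in L_{C,\mathbb Q}).\tag{6}$$
Indeed, for $m=a_i-b_i$ the two sides differ by an integer that is $o(1)$. The general case follows by linearity.

Write an arbitrary $m$ as $m'+m_C$ according to (3). Suppose that $\langle v_F,m\rangle\neq0$ for some $F$ with $p'\not\equiv_{P_F}q'$. A meridian of $Z_F(z_p)$ moves $\xi_p$ by $v_F$ and fixes $\xi_q$. Thus $\langle\xi_q-\xi_p,m\rangle$ is not constant.

If there is no such $F$, the sum in (6) vanishes for $m_C$, by Lemma 1. Then $\langle\xi_q-\xi_p,m\rangle$ is constant exactly when $m'\in K'$, and it has the asserted value. This proves (α).

Similarly, if $\langle v_F,m\rangle\ne0$ for an active $F$, then a $B$-loop changes $\langle\xi_p,m\rangle$. Otherwise $\langle\xi_p,m_C\rangle$ is independent of $c_B$ by (5), and the condition reduces to $m'\in N_{s-1}$. This proves (β) and completes the proof of Theorem B. ∎

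## 6. Consequences

### 6.1. Irreducible systems

Suppose $s=1$. The finite group $H=\Lambda/\mathbb Z^n$ acts freely on $X$ with $d$ orbits. Condition (a) is automatic, and a face is frozen exactly when it misses $B$. Theorem B becomes the following statement.

**Corollary 1.** If $A$ is irreducible and $B\neq\emptyset$, then
$$G_B=\Big\{(h_1,\dots,h_d;\pi)\in H\wr\mathfrak S_d:\ h_1+\dots+h_d\in\big\langle v_F\bmod\mathbb Z^n: F\cap B\ne\emptyset\big\rangle\Big\}.$$
In particular, Esterov's conjectured equality $G=H\wr\mathfrak S_d$ holds if and only if the vectors $v_F$ generate $H$.

The case $H=0$ recovers the symmetric-group theorems of [E, BB, BBBY] quoted in the introduction.

**Example: two trinomials.** Consider
$$c_0+c_1u^2+c_2uv=0,\qquad c_3+c_4uv+c_5v^3=0,\qquad u=x_1^h,\quad v=x_2^k.$$
Here $d=6$ and $H=\mathbb Z/h\times\mathbb Z/k$. The essential faces are the four vertices carrying $c_0,c_1,c_3,c_5$. In the basis dual to $u,v$, their vectors are $\pm(3,0)$ and $\pm(0,2)$. Thus $G$ has index $\gcd(h,3)\gcd(k,2)$ in $H\wr\mathfrak S_6$.

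We can also determine exactly which subsets of roots have a single-valued trace. These are the subsets that a trace test cannot distinguish from a complete solution set. Examples were given in [BB, §4.1].

**Corollary 2.** Let $A$ be irreducible, $d\ge2$, $B\ne\emptyset$, $0\neq m\in\mathbb Z^n$ and $S\subseteq X$. The trace $\sum_{x\in S}x^m$ is invariant under $G_B$ if and only if one of the following holds:

- $m\in L$, and $S$ meets all $H$-orbits in the same number of points;
- $m\notin L$, and the trace of the intersection of $S$ with each $H$-orbit is zero.

*Proof.* Sufficiency is clear. For necessity, choose orbit representatives $x_1,\dots,x_d$. The $i$-th orbit contributes $\alpha_ix_i^m$ to the trace, for a constant $\alpha_i$.

The group $G_B$ contains the $H$-equivariant exchange of $x_i$ and $x_j$, and $x_i^m\ne x_j^m$ by (α). Hence $\alpha_i=\alpha_j$. If $m\in L$, then $\alpha_i$ is the number of points of $S$ in the $i$-th orbit. If $m\notin L$, a change of one representative multiplies its $\alpha_i$ by a nontrivial root of unity, so every $\alpha_i$ is zero. ∎

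### 6.2. Triangular systems

Suppose that no block is lacunary, meaning that $\bar L=M/M'$ for every block. Write $d_j$ for the number $d$ of block $j$.

We define sets $D(m)$ of block indices recursively, with $D(0)=\emptyset$ and $D(S)=\bigcup_{m\in S}D(m)$. Let $m\in M_j\setminus M_{j-1}$.

- If $d_j\ge2$, write $m=l+m'$ with $l\in L$ and $m'\in M'$. Put $D(m)=\{j\}\cup D(P_E)\cup D(m')$.
- If $d_j=1$, write $m=l+m'$ with $l\in L_C$ and $m'\in M'$. Put $D(m)=D(m')\cup\bigcup_{\langle v_F,m\rangle\ne0}D(P_F)$.

Let $D_j=D(P_E)$, where $E$ is block $j$.

**Corollary 3.** If no block is lacunary, $X$ can be identified with $\prod_j\{1,\dots,d_j\}$ so that $G$ is a generalized wreath product. It consists of all maps that apply to each coordinate $j$ a permutation depending arbitrarily on the coordinates in $D_j$. In particular,
$$|G|=\prod_{j=1}^s(d_j!)^{\prod_{i\in D_j}d_i}.$$

*Proof.* We also prove by induction that two roots agree on $x^m$ exactly when their coordinates in $D(m)$ agree. This shows as well that $D(m)$ is well defined.

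Since $M=L+M'$, the $d_s$ roots over $z$ are distinguished by $x|_L$. By Lemma 2, the set of these restrictions depends only on $z|_{P_E}$. Number each such set to obtain the last coordinate. The assertion about $D(m)$ now follows from §5.3 when $d_s\ge2$, and from (α) and (5) when $d_s=1$.

The group $G$ preserves equality of the restrictions $x|_L$, so its elements have the stated form. It surjects onto $G'$. By Proposition 4, it contains every map of the stated form that is trivial on $X'$. ∎

When blocks are lacunary, condition (b) couples different fibres.

**Example.** Let $z_1$ and $z_2$ be roots of independent general polynomials of degrees $a$ and $b$. For $d\ge2$, add the equation
$$(c_0+c_1z_1)+c_2y^h+(c_3+c_4z_2)y^{hd}=0.$$
Choose $\omega$ large on the terms with coefficients $c_1$ and $c_4$. The first two blocks then act through $\mathfrak S_a\times\mathfrak S_b$.

For the last block, $P_E=\mathbb Z^2$. Its two essential faces have $P_F=\mathbb Z\oplus0$ and $P_F=0\oplus\mathbb Z$. Each of the $ab$ fibres carries $(\mathbb Z/h)\wr\mathfrak S_d$. The only constraint is that the $a\times b$ matrix of displacements modulo $h$ has the form $(u_i+w_k)$. Hence
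$$|G|=a!\,b!\,(d!\,h^{d-1})^{ab}\,h^{a+b-1}.$$

**Example.** For the system
$$c_0+c_1z^6=0,\qquad (c_2+c_3z^2)+(c_4+c_5z^3)y^h=0,$$
the same computation gives $G\cong(\mathbb Z/h)^4\rtimes\mathbb Z/6$. The coupling can be checked directly. If $y_i$ lies over $\mathbf e(i/6)z$, then $(y_0y_1)^h=(y_3y_4)^h$, so $y_0y_1/(y_3y_4)$ is constant.

As I read it, the description of the auxiliary group $G_V$ in the introduction of the arXiv version of [EL2] would give the full wreath product here. The relation above rules that out for $h\ge2$. Our proofs use no result of [EL2].

### 6.3. Other ground fields

An element of $\Omega/\mathbb Z^n$ is a pair $(\mathbf C,\rho)$, where $\mathbf C$ is a tuple of mixed cells and $\rho=\mathbf e(\theta)$ is a vector of roots of unity.

**Corollary 4.** For any subfield $\Bbbk\subseteq\mathbb C$, the Galois group of the system over $\Bbbk(c)$ is generated by $G$ and the permutations
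$$(\mathbf C,\rho)\mapsto(\mathbf C,\chi(\rho)),\qquad\chi\in\operatorname{Gal}(\bar\Bbbk/\Bbbk).$$

*Proof.* The root labelled $(\mathbf C,\rho)$ is close to the root $\rho\,c^\nu$ of the $n$ binomial equations selected by $\mathbf C$. Here $c^\nu$ is a vector of monomials with rational exponents that depend only on $\mathbf C$.

By the implicit function theorem, the exact root is $\rho\,c^\nu\,\Psi_{\mathbf C}$, where $\Psi_{\mathbf C}$ is a vector of power series with rational coefficients. Its arguments are the ratios, at the binomial root, of the omitted terms of each equation to a retained term. Each ratio is a root of unity times a fractional monomial in $c$.

Take the successive parameters $\varepsilon$ in §5.1 small enough. These ratios are then small, and every root is given by an absolutely convergent series in fractional monomials. Each coefficient of such a series is a finite sum and lies in a cyclotomic field.

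Applying $\chi$ to the coefficients preserves all polynomial relations over $\Bbbk[c]$ and replaces $\rho$ by $\chi(\rho)$. This gives a lift of $\chi$ to $\operatorname{Gal}(\bar\Bbbk(c)(X)/\Bbbk(c))$ that acts as stated. The kernel of the map from this group to $\operatorname{Gal}(\bar\Bbbk/\Bbbk)$ is the geometric group $G$. ∎
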